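\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\mathrm e}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}

\title{Lattice Points in Ovals of Finite Smoothness: Below the Exponent $5/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the lattice point discrepancy of the dilates $R\Omega$ of a planar convex set with positive curvature. For every $C^3$ boundary we prove the bound $O(R^{23/37+\varepsilon})$. This improves Huxley's exponent $131/208$ and passes the value $5/8$ that he suggested as a limit of the Bombieri--Iwaniec method. We also show that an exponent below $5/8$ holds for all $C^s$ boundaries if and only if $s>5/2$, and that the optimal exponent above this threshold is $s/(2s-1)+O((s-5/2)^3)$. The proofs use Poisson summation, a reduction to short sums attached to unimodular lattices, and decoupling for cones over moment curves.
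\end{abstract}

\maketitle

\section{Introduction}

An \emph{oval} is a compact convex set $\Omega\subset\R^2$ whose boundary is a $C^2$ curve of positive curvature. For $R\ge2$ and $z\in\R^2$, its lattice point discrepancy is
\[
 \E_\Omega(R,z)=\#\bigl((R\Omega+z)\cap\Z^2\bigr)-R^2|\Omega|.
\]
The case of the disc with $z=0$ is Gauss's circle problem, where the conjectured bound is $O(R^{1/2+\varepsilon})$. Van der Corput \cite{vdC} proved $\E_\Omega\lesssim R^{2/3}$ for every oval, and Jarn\'ik \cite{Jarnik} showed that bounds on the curvature alone give nothing better. Iwaniec and Mozzochi \cite{IM} adapted the Bombieri--Iwaniec method \cite{BI} to the disc. Huxley extended their work to all ovals with $C^3$ boundary, and in \cite{Huxley03} he reached
\begin{equation}\label{eq:huxley}
 |\E_\Omega(R,z)|\lesssim_{\Omega,\varepsilon}R^{131/208+\varepsilon},\qquad 131/208=0.62980\ldots.
\end{equation}
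As far as we know, this is still the best bound for that class. He had earlier suggested $5/8$ as a possible limit of the method \cite[p.~280]{Huxley93}.

We ask whether $5/8$ can be passed for every $C^3$ oval, and how much smoothness this takes. For $2<s<3$, an oval is of class $C^s$ if its curvature is H\"older continuous of order $s-2$. The first question has a positive answer.

\begin{theorem}\label{thm:main}
Let $\Omega$ be an oval of class $C^3$, or only of class $C^{11/4}$. For every $\varepsilon>0$,
\[
 |\E_\Omega(R,z)|\lesssim_{\Omega,\varepsilon}R^{23/37+\varepsilon}
 \qquad(R\ge2,\ z\in\R^2).
\]
\end{theorem}

For the disc, Li and Yang \cite{LY} lowered the exponent in \eqref{eq:huxley} to $0.62896\ldots$. Cen, Gao, Zhang and Zhang \cite{CGZZ} passed $5/8$ with the exponent $209/335$, and Wang \cite{Wang} obtained $293/470=0.62340\ldots$. The last two proofs expand an explicit phase to the sixth order, so they do not apply to $C^3$ curves. Since $23/37=0.62162\ldots$, Theorem~\ref{thm:main} improves these bounds as well.

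For the second question, let $\theta(s)$ be the infimum of all $\theta$ such that $|\E_\Omega(R,0)|\lesssim_\Omega R^\theta$ for every $C^s$ oval. This function is nonincreasing.

\begin{theorem}\label{thm:threshold}
There is an absolute constant $C$ such that, for $5/2\le s<3$,
\begin{equation}\label{eq:threshold}
 \frac{s}{2s-1}\le\theta(s)\le\frac{s}{2s-1}+C\Bigl(s-\frac52\Bigr)^3.
\end{equation}
In particular, $\theta(s)<5/8$ if and only if $s>5/2$.
\end{theorem}

Thus $5/8$ is a true obstruction for ovals of class $C^{5/2}$, and any additional H\"older regularity removes it. We do not determine $\theta(s)$ exactly for any $s>5/2$.

We approximate the boundary only by arcs of parabolas. Each arc determines a unimodular lattice, and we count coincidences between these lattices as in the second spacing problem of \cite{BI,IM,Huxley93}. For the resulting short sums we prove three estimates. One is a level set bound deduced from a theorem of Guth and Maldague \cite{GM}; keeping its fourth and sixth power terms apart is an idea of \cite{CGZZ}. Another is a twelfth moment over the space of lattices. It is proved by linearizing and decoupling at successive scales, as in \cite{PS,BHS}; decoupling has also entered homogeneous dynamics through \cite{GGW,LMWY}. The third gives higher moments by averaging over the axis of the parabola. It takes the place of higher derivative tests at low frequencies.

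\medskip

Section~\ref{sec:poisson} applies Poisson summation and transfers the problem to the space of lattices. Section~\ref{sec:decoupling} contains the three estimates for short sums. In Section~\ref{sec:main} we choose the length of these sums and deduce Theorem~\ref{thm:main}. Both bounds in Theorem~\ref{thm:threshold} are obtained in Section~\ref{sec:threshold}.

\medskip

\noindent{\bf Notations.}
Put $\e(t)=\exp(2\pi it)$. We write $U\lesssim V$ for $U\le CV$, and $U\asymp V$ if also $V\lesssim U$. Constants may depend on $\Omega$ and on fixed parameters such as $s,p,d,A$. The notation $U\lessapprox V$ allows a further factor $C_\varepsilon R^\varepsilon$ for every $\varepsilon>0$; in Section~\ref{sec:decoupling} the factor is $C_\varepsilon T^\varepsilon$. A starred sum runs over primitive lattice vectors.

\section{Poisson summation and the space of lattices}\label{sec:poisson}

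Let $\Omega$ be a $C^s$ oval with $5/2\le s<3$. Since $z$ is arbitrary, we may assume that the origin is an interior point. Let $\phi(v)=\max_{x\in\Omega}x\cdot v$ be the support function, and let $\rho(v)$ be the radius of curvature at the point where the maximum is attained. Away from the origin $\phi\in C^s$ and $\rho\in C^{s-2}$. On the unit circle $\rho=\phi+\phi''$.

\begin{lemma}\label{lem:poisson}
Let $\chi$ be an even Schwartz function, let $0<\delta\le1$, and put
$\E^*(R,z)=\int\E_\Omega(R,z+\delta\zeta)\chi(\zeta)\,d\zeta$. Then
\begin{equation}\label{eq:poisson}
 \E^*(R,z)=\frac{\sqrt R}{\pi}\sum_{v\in\Z^2\setminus0}
 \frac{\widehat\chi(\delta v)\sqrt{\rho(v)}}{|v|^{3/2}}
 \cos2\pi\Bigl(R\phi(v)+z\cdot v-\frac38\Bigr)+O\bigl((R/\delta)^{1/4}\bigr).
\end{equation}
The constant depends only on $\chi$ and on upper bounds for $\|\phi\|_{C^{5/2}(S^1)}$ and $1/\rho$.
\end{lemma}

\begin{proof}
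Fix $v$ with $|v|\ge1$ and put $\omega=v/|v|$. Let $\ell(r)$ be the length of the chord of $\Omega$ on the line $x\cdot\omega=\phi(\omega)-r$. Then
\[
 \widehat{1_\Omega}(v)=\e(-\phi(v))\int\ell(r)\e(|v|r)\,dr.
\]
Near $r=0$ the boundary is a graph $r=F(x)$ with $F(0)=F'(0)=0$ and $F''(x)=\rho(v)^{-1}+O(|x|^{1/2})$. The branches of the inverse function have derivatives $1/F'$ and $-F''/F'^3$. Hence
\[
 \ell(r)=2\sqrt{2\rho(v)r}+\ell_1(r),\qquad |\ell_1^{(i)}(r)|\lesssim r^{3/4-i}\quad(i=0,1,2).
\]
With a fixed smooth cutoff near $0$, the first term contributes $(2\pi)^{-1}\sqrt{\rho(v)}\,|v|^{-3/2}\e(3/8)+O(|v|^{-2})$ to the integral. A smooth dyadic piece of $\ell_1$ with $r\asymp r_0$ contributes $O(\min(r_0^{7/4},|v|^{-2}r_0^{-1/4}))$, and these bounds sum to $O(|v|^{-7/4})$. The other end of the support of $\ell$ is treated in the same way. In between, $\ell$ is $C^2$ and contributes $O(|v|^{-2})$. Therefore
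\[
 \widehat{1_\Omega}(v)=\frac{\sqrt{\rho(v)}\,\e(\frac38-\phi(v))+\sqrt{\rho(-v)}\,\e(\phi(-v)-\frac38)}{2\pi|v|^{3/2}}+O(|v|^{-7/4}).
\]
Insert this in the Poisson formula $\E^*(R,z)=R^2\sum_{v\ne0}\widehat{1_\Omega}(-Rv)\widehat\chi(\delta v)\e(z\cdot v)$.
\end{proof}

Fix $1/2<\theta<2/3$, let $R$ be large, and take $\delta=R^{\theta-1+\varepsilon}$. Let $\chi\ge0$ have integral one and be supported in a disc about $0$ inside $\Omega$. By convexity,
\[
 \E^*(R-\delta,z)-O(R\delta)\le\E_\Omega(R,z)\le\E^*(R+\delta,z)+O(R\delta).
\]
The terms of \eqref{eq:poisson} with $|v|\gtrsim R^{1-\theta}$ are negligible. After a smooth partition of unity and rotations by right angles, we are left with $O(\log R)$ expressions $R^{1/2}H^{-3/2}S(H)$, where
\[
 S(H)=\sum_{v\in\Z^2}W\Bigl(\frac{v_1}H,\frac{v_2}{v_1}\Bigr)\,a\Bigl(\frac{v_2}{v_1}\Bigr)\,
 \e\Bigl(Rv_1f\Bigl(\frac{v_2}{v_1}\Bigr)\Bigr).
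\]
Here $W$ is supported in $[1,4]\times[-2,2]$ and has bounded derivatives. On $[-3,3]$, the functions $a$ and $f''$ have bounded $C^{s-2}$ norms and $f''\asymp1$. The term $z\cdot v$ has been absorbed in the linear part of $f$.

Write $H=R^h$. We say that $S(H)$ has \emph{saving} $\mu$ if $|S(H)|\lessapprox H^2R^{-\mu}$. The bound $|\E_\Omega|\lessapprox R^\theta$ follows once we have a saving
\begin{equation}\label{eq:goal}
 \mu\ge\frac{1+h}2-\theta
\end{equation}
for $2\theta-1\le h\le1-\theta$. For smaller $h$ the trivial bound suffices.

Let $X=SL_2(\R)/SL_2(\Z)$ be the space of unimodular lattices, with its invariant probability measure $d\Lambda$. For a large constant $A$, put
\[
 \Phi(x,y)=y^2/x,\qquad \Delta_A=\{(x,y):A^{-1}\le x\le A,\ |y|\le Ax\}.
\]
Given $L\ge1$ and $T\ge2$, define
\[
 \mathcal F(\Lambda)=\sup_w\Bigl|\sideset{}{^*}\sum_{v\in\Lambda}w(v/L)\e\bigl(T\Phi(v/L)\bigr)\Bigr|,
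 \qquad \M_p(L,T)=\|\mathcal F\|_{L^p(X)}.
\]
The supremum is over continuous $w$ that vanish outside $\Delta_A$ and satisfy $\|\widehat w\|_1\le1$. This class is invariant under multiplication by linear phases. Also $\|\widehat w\|_1\lesssim\|w\|_{C^2}$ for functions with this support, by Cauchy--Schwarz and Plancherel.

To apply this to $S(H)$, we choose $1\le L\le H$ and set
\begin{equation}\label{eq:parameters}
 Q=H/L,\qquad T=RH/Q^4.
\end{equation}
We call $L$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
 \max(L^2,R^{1/5})\le T\le Q^{2s-4}.
\end{equation}
The upper bound is equivalent to $RHQ^{-2s}\le1$. For $|u|\le3$, put $c=c(u)=(f''(u)/2)^{1/3}$ and
\[
 g_u=\begin{pmatrix}1/(cQ)&0\\-cQu&cQ\end{pmatrix},\qquad
 B=\Bigl\{b\in SL_2(\R):|b_{11}-1|,\,|b_{12}|\le\frac1T,\ |b_{21}|\le1\Bigr\}.
\]
The Haar measure of $B$ is $|B|\asymp T^{-2}$. Define a density $\mathcal D$ on $X$ by
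\begin{equation}\label{eq:density}
 \int_XG\,\mathcal D\,d\Lambda=\int_{-3}^3\frac1{|B|}\int_BG(bg_u\Z^2)\,db\,du\qquad(G\ge0).
\end{equation}

\begin{lemma}\label{lem:spacing}
If $L$ is admissible, then $\|\mathcal D\|_1=6$ and $\|\mathcal D\|_2^2\lessapprox1+T^2/Q^2$.
\end{lemma}

\begin{proof}
The first claim is clear. With compatible normalizations of the measures, unfolding gives
$\mathcal D(g\Z^2)=|B|^{-1}\sum_\gamma\int_{-3}^31_B(g\gamma g_u^{-1})\,du$, where $\gamma$ runs over $SL_2(\Z)$. Taking $G=\mathcal D$ in \eqref{eq:density}, we get
\[
 \|\mathcal D\|_2^2\lesssim T^2\sum_\gamma|E_\gamma|,\qquad
 E_\gamma=\{(u,u')\in[-3,3]^2:g_{u'}\gamma g_u^{-1}\in B^{-1}B\}.
\]
A matrix in $B^{-1}B$ has diagonal entries $1+O(1/T)$, upper right entry $O(1/T)$ and lower left entry $O(1)$. Write $\gamma=\left(\begin{smallmatrix}\gamma_1&q\\\gamma_3&\gamma_4\end{smallmatrix}\right)$. Multiplying out, we find that on $E_\gamma$
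\begin{gather}
 |q|\lesssim Q^2/T,\qquad |\gamma_4-qu'|\lesssim1,\label{eq:entries1}\\
 \gamma_1+qu=\frac{c(u')}{c(u)}+O\Bigl(\frac1T\Bigr),\qquad
 u'=\frac{\gamma_3+\gamma_4u}{\gamma_1+qu}+O(Q^{-2}).\label{eq:entries2}
\end{gather}
There are $O(1)$ such matrices with $q=0$, and each has $|E_\gamma|\lesssim Q^{-2}$. For fixed $q\ne0$ there are $O(|q|)$ of them, because $|\gamma_1|,|\gamma_4|\lesssim|q|$ and $\gamma_1\gamma_4\equiv1\pmod q$.

Let $q\ne0$, take two points $(u_i,u_i')$ of $E_\gamma$, and put $\lambda=|u_1-u_2|$. Since $\gamma_1+qu_i\asymp1$, the second relation in \eqref{eq:entries2} gives $|u_1'-u_2'|\lesssim\lambda+Q^{-2}$. The first relation and \eqref{eq:admissible} then give
\[
 |q|\lambda\lesssim(\lambda+Q^{-2})^{s-2}+T^{-1}\lesssim\lambda^{1/2}+T^{-1}.
\]
Thus $\lambda\lesssim q^{-2}+(|q|T)^{-1}$. For each $u$, the variable $u'$ lies in an interval of length $O(Q^{-2})$. By \eqref{eq:entries1},
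\[
 \|\mathcal D\|_2^2\lesssim\frac{T^2}{Q^2}\Bigl(1+\sum_{1\le q\lesssim Q^2/T}\Bigl(\frac1q+\frac1T\Bigr)\Bigr)
 \lesssim1+\frac{T^2}{Q^2}\log R.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:transfer}
If $L$ is admissible and $2\le p<\infty$, then
\[
 |S(H)|\lessapprox Q^2\Bigl(1+\frac{T^2}{Q^2}\Bigr)^{1/p}\sum_{1\le j\le L}\M_p(L/j,T)+\frac{H^2}L.
\]
\end{lemma}

\begin{proof}
Sort the vectors by $j=\gcd(v_1,v_2)$. Those with $j>L$ number $O(H^2/L)$. For $j\le L$ we obtain a sum of the same shape over primitive vectors, with $(R,H,L)$ replaced by $(jR,H/j,L/j)$. This leaves $Q$, $T$ and $\mathcal D$ unchanged, so it suffices to treat $j=1$.

Let $\omega\ge0$ be smooth, supported in $[-1,1]$ and of integral one. Insert the identity $1=Q^2\int\omega(Q^2(v_2/v_1-u))\,du$, and replace $a(v_2/v_1)$ by $a(u)$. The total error is $O(H^2Q^{4-2s})=O(H^2/L)$. What remains is $Q^2\int_{-3}^3a(u)S_u\,du$, where
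\[
 S_u=\sideset{}{^*}\sum_{v\in\Z^2}W\Bigl(\frac{v_1}H,\frac{v_2}{v_1}\Bigr)\,
 \omega\Bigl(Q^2\Bigl(\frac{v_2}{v_1}-u\Bigr)\Bigr)\e\Bigl(Rv_1f\Bigl(\frac{v_2}{v_1}\Bigr)\Bigr).
\]
Put $(x,y)=g_uv/L$, so that $x=v_1/(cH)$ and $y/x=c^2Q^2(v_2/v_1-u)$. Expand $f$ about $u$. The terms of degree zero and one give a linear function of $(x,y)$, and the quadratic term gives exactly $T\Phi(x,y)$. The remainder has $C^2$ norm $O(RHQ^{-2s})=O(1)$ in $(x,y)$ on the support of the weight.

Each $b\in B$ is the product of a bounded shear $(x,y)\mapsto(x,y+\sigma x)$ and a matrix within $O(1/T)$ of the identity. A shear changes $\Phi$ by a linear function. So on that support $T\Phi\circ b-T\Phi$ is a linear function plus a function bounded in $C^2$. If $A$ is large enough, it follows that
\[
 |S_u|\lesssim\mathcal F(bg_u\Z^2)\qquad(b\in B).
\]
Hence $\int|S_u|\,du\lesssim\int_X\mathcal F\mathcal D\le\M_p(L,T)\|\mathcal D\|_1^{1-2/p}\|\mathcal D\|_2^{2/p}$, and Lemma~\ref{lem:spacing} applies.
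\end{proof}

\section{Decoupling and rescaling}\label{sec:decoupling}

In this section $n=L^2\ge1$ and $T\ge\max(n,2)$. For $\Lambda\in X$, a set $\Delta\subset\Delta_{O(1)}$ and a real function $\Psi$, put
\[
 F_\Lambda(\xi;\Delta,\Psi)=\sideset{}{^*}\sum_{v\in\Lambda,\ v/L\in\Delta}\e\bigl(\xi\cdot v+\Psi(v/L)\bigr).
\]
Here $\xi$ lies on the torus $\R^2/\Lambda^\vee$ of measure one, where $\Lambda^\vee$ is the dual lattice. We write $v/L=(x,y)$ and $\sigma=y/x$. Two different vectors in the sum have a nonzero integer determinant, so their slopes $\sigma$ differ by $\gtrsim1/n$. In particular, the sum has $O(n)$ terms.

Let $1/Z$ be the length of a shortest nonzero vector of $\Lambda$, and hence of $\Lambda^\vee$. We have
\begin{equation}\label{eq:bernstein}
 \bigl|\{\xi:|F_\Lambda(\xi)|\ge\tfrac12\|F_\Lambda\|_\infty\}\bigr|\gtrsim1/n.
\end{equation}
Indeed, by Bernstein's inequality this set contains a disc of radius $\gtrsim1/L$, which proves \eqref{eq:bernstein} when $Z\lesssim L$. If $Z/L$ is large, all lattice vectors of length $O(L)$ are collinear, and the sum has at most one term.

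Put $\Phi_\beta(x,y)=y^2/(x+\beta y)$. The unimodular map
\begin{equation}\label{eq:triangular}
 g(x,y)=\bigl(r^{-1}(x+\beta y),\,ry\bigr)
\end{equation}
satisfies $\Phi\circ g=r^3\Phi_\beta$. If $1\le r^3\le2$ and $|\beta|\le\beta_0$, with $\beta_0>0$ small in terms of $A$, then $g^{-1}\Delta_A\subset\Delta_{2A}$. The invariance of $d\Lambda$ and Fourier inversion for $w\circ g$ give
\begin{equation}\label{eq:free}
 \M_p(L,T)^p\le\int_X\|F_\Lambda(\cdot\,;\Delta_{2A},t\Phi_\beta)\|_\infty^p\,d\Lambda
 \qquad(T\le t\le2T,\ |\beta|\le\beta_0).
\end{equation}
We are therefore free to average over $t$ and $\beta$.

We need the following known consequence of decoupling for the moment curve. The deduction is that of Pramanik and Seeger \cite{PS}.

\begin{lemma}\label{lem:cone}
Let $d\ge2$ and $2\le p<\infty$. Let $I$ run over $K$ consecutive intervals of length $\delta\le1$ in $[-A,A]$. Let $f_I$ be Schwartz functions on a Euclidean space. Suppose that, in the first $d+1$ coordinates, the support of $\widehat{f_I}$ lies within $A\delta^d$ of
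\[
 \{x(1,\sigma,\ldots,\sigma^d):A^{-1}\le x\le A,\ \sigma\in I\}.
\]
Then
\begin{equation}\label{eq:cone}
 \Bigl\|\sum_If_I\Bigr\|_p\lesssim_\varepsilon K^\varepsilon\Bigl(1+K^{\frac12-\frac{d(d+1)}{2p}}\Bigr)\Bigl(\sum_I\|f_I\|_p^2\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Bourgain, Demeter and Guth \cite{BDG} proved \eqref{eq:cone} for the $O(K^{-d})$-neighborhoods of $K$ equal arcs of $\{(\sigma,\ldots,\sigma^d):0\le\sigma\le1\}$. By Fubini's theorem, extra coordinates are harmless.

Let $K_1=\lceil K^\varepsilon\rceil$. At the cost of a factor $O(K_1^d)$, localize the first frequency coordinate smoothly to an interval of length $K_1^{-d}$. Consider a union of consecutive intervals $I$, with left end $\sigma_0$ and length $\delta'$. The linear map induced by $\sigma\mapsto(\sigma-\sigma_0)/\delta'$ preserves the first coordinate and the cone. It turns the error $A\delta^d$ into $O((\delta/\delta')^d)$. The next $d$ coordinates then lie within $O(K_1^{-d}+(\delta/\delta')^d)$ of a fixed dilate of the moment curve. So we may decouple this union into $\min(K_1,\delta'/\delta)$ parts. After $O(1/\varepsilon)$ such steps we reach \eqref{eq:cone} with $O(\varepsilon)$ in place of $\varepsilon$.
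\end{proof}

\begin{lemma}\label{lem:twelve}
We have $\M_{12}(L,T)\lessapprox n(n^{-5/12}+T^{-5/24})$.
\end{lemma}

\begin{proof}
Write $[\Delta,\Psi]=(\int_X\|F_\Lambda(\cdot\,;\Delta,\Psi)\|_{12}^{12}\,d\Lambda)^{1/12}$. We use three properties of this quantity.
\begin{enumerate}
\item[(a)] $[g\Delta,\Psi]=[\Delta,\Psi\circ g]$ for $g\in SL_2(\R)$, and adding a linear function to $\Psi$ has no effect.
\item[(b)] $[\Delta,\Psi]\lesssim[\Delta',\Psi]$ if $\Delta$ is a convex quadrilateral contained in $\Delta'$.
\item[(c)] $[\Delta,\Psi]\asymp[\Delta,\Psi']$ if $\Delta\subset\Delta_{A'}$ and $\Psi-\Psi'$ is bounded in $C^2(\Delta_{2A'})$, for a fixed $A'$.
\end{enumerate}
Property (a) is the invariance of the measures. For (b), it suffices that frequency projections onto half-planes be uniformly bounded on $L^{12}$ of the torus. As there are finitely many frequencies, we may take the boundary line rational, and a change of basis reduces this to M.~Riesz's theorem. For (c), multiply $\e(\Psi-\Psi')$ by a smooth cutoff, write the product as a Fourier integral, and use Minkowski's inequality. The devices in (b) and (c) are used in the same way to remove cutoffs in \cite{FFGH}.

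Put $\mathcal N_A(L,T)=[\Delta_A,T\Phi]$. We may assume that $T$ is large. Fix $K=T^\varepsilon$; this value of $K$ is kept when the other parameters change. We claim that, as long as $n\ge K$ and $T\ge K^8$,
\begin{equation}\label{eq:step}
 \mathcal N_A(L,T)\lesssim_\varepsilon K^{1/2+\varepsilon}\mathcal N_{4A}(L/\sqrt K,\,T/K^2)+1.
\end{equation}

For $\zeta\in\R^4$, let $\Psi_\zeta=T\Phi+x(\zeta_0+\zeta_1\sigma+\zeta_2\sigma^2+\zeta_3\sigma^3)$. Suppose that $|\zeta|\le K^4$, and take $r^3=1+\zeta_2/T$ and $\beta=-\zeta_3/T$ in \eqref{eq:triangular}. Then
\[
 T\Phi\circ g=\frac{(T+\zeta_2)x\sigma^2}{1-\zeta_3\sigma/T}.
\]
This differs from $\Psi_\zeta$ by a linear function and an error of $C^2$ norm $O(|\zeta|^2/T)=O(1)$. Divide $\Delta_{2A}$ into $O(K)$ pieces $\Delta(I)$ according to $\sigma\in I$, where $|I|=1/K$. By (a), (b) and (c),
\begin{equation}\label{eq:compare}
 \mathcal N_A(L,T)\lesssim[\Delta_{2A},\Psi_\zeta],\qquad
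 [\Delta(I),\Psi_\zeta]\lesssim[g\Delta(I),T\Phi].
\end{equation}
On $g\Delta(I)$ we have $(4A)^{-1}\le x\le4A$ and $|\sigma-\sigma_I|\le2/K$, where $\sigma_I$ is the center of $I$. Apply the shear $y\mapsto y-\sigma_Ix$ and then the matrix $\operatorname{diag}(K^{-1/2},K^{1/2})$. Replacing $L$ by $L/\sqrt K$, we get the new coordinates $(x,K(y-\sigma_Ix))$. In these coordinates the phase is $TK^{-2}\Phi$ plus a linear function. Hence
\begin{equation}\label{eq:rescale}
 [g\Delta(I),T\Phi]\lesssim\mathcal N_{4A}(L/\sqrt K,\,T/K^2).
\end{equation}

Let $\psi$ be a Schwartz function with compact Fourier support and $|\psi|\ge1$ on the unit ball. For fixed $\Lambda$ and $\xi$, apply Lemma~\ref{lem:cone} with $d=3$ and $p=12$ to
\[
 f_I(\zeta)=\psi(\zeta/K^3)F_\Lambda(\xi;\Delta(I),\Psi_\zeta).
\]
Take $L^{12}$ norms in $(\xi,\Lambda)$ and use Minkowski's inequality, \eqref{eq:compare} and \eqref{eq:rescale}. The region $|\zeta|>K^4$ is negligible, since $|F_\Lambda|\lesssim n\le K^{1/\varepsilon}$. This proves \eqref{eq:step}.

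The ratio $n/\sqrt T$ is preserved in \eqref{eq:step}. After $O(1/\varepsilon)$ steps the iteration therefore stops at a value $1\le n'\le K^4(1+n/\sqrt T)$. A sum of $O(n')$ distinct characters has $L^{12}$ norm $O(n'^{11/12})$. Thus
\[
 \mathcal N_{2A}(L,T)\lesssim_\varepsilon T^{O(\varepsilon)}(n/n')^{1/2}n'^{11/12}
 \lesssim T^{O(\varepsilon)}n^{1/2}(1+n/\sqrt T)^{5/12}.
\]
Finally, $\M_{12}(L,T)\lesssim n^{1/12}\mathcal N_{2A}(L,T)$ by \eqref{eq:bernstein} and \eqref{eq:free}.
\end{proof}

When $T$ is a large power of $n$, the average over $\beta$ gives square-root cancellation beyond the twelfth moment.

\begin{lemma}\label{lem:high}
We have $\M_p(L,T)\lessapprox n^{1/2+1/p}$ in each of the following cases.
\begin{enumerate}
\item $p\in\{14,16\}$ and $T\ge n^{p-6}$.
\item $p\ge16$ is an even integer and $T\ge n^{p^{3/2}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $n$ is large. By \eqref{eq:bernstein} and \eqref{eq:free}, it suffices to show, for each $\Lambda$, that the mean of $|F_\Lambda(\xi;\Delta_{2A},t\Phi_\beta)|^p$ over $\xi,t,\beta$ is $\lessapprox n^{p/2}$.

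Let $\mathbf v$ run over the $p$-tuples of vectors in the sum with $\sum_i\pm v_i=0$, where the first $p/2$ signs are positive and the others negative. Put
\[
 P_{\mathbf v}(\beta)=\sum_i\pm\frac{y_i^2}{x_i+\beta y_i}.
\]
Majorize the interval $[T,2T]$ by a nonnegative function with Fourier support in $[-1/T,1/T]$. The mean is then bounded by a constant times
\begin{equation}\label{eq:sublevel}
 \sum_{\mathbf v}\bigl|\{|\beta|\le\beta_0:|P_{\mathbf v}(\beta)|\le1/T\}\bigr|.
\end{equation}

We first count tuples for a fixed $|\beta|\le2\beta_0$. With $\tilde x=x+\beta y$ and $\tilde\sigma=y/\tilde x$, we have
\[
 \sum_i\pm\tilde x_i=\sum_i\pm\tilde x_i\tilde\sigma_i=0,\qquad
 P_{\mathbf v}^{(l)}(\beta)=(-1)^l\,l!\sum_i\pm\tilde x_i\tilde\sigma_i^{\,l+2}.
\]
The slopes $\tilde\sigma$ are again separated by $\gtrsim1/n$. The number of tuples with $|\sum_i\pm\tilde x_i\tilde\sigma_i^{\,l}|\lesssim\delta_l$ for $0\le l\le d$ is at most a constant times
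\[
 \delta_0\cdots\delta_d\int_{\R^{d+1}}\Bigl|\psi(\delta_0\zeta_0,\ldots,\delta_d\zeta_d)
 \sideset{}{^*}\sum_v\e\Bigl(\tilde x\sum_{l=0}^d\zeta_l\tilde\sigma^l\Bigr)\Bigr|^p\,d\zeta.
\]
Here $\widehat\psi\ge0$ is an even bump function equal to one on a large ball. Apply Lemma~\ref{lem:cone} with $\delta=1/n$ and $\delta_l=n^{-d}$. This gives
\begin{equation}\label{eq:count}
 \#\{\mathbf v:|P_{\mathbf v}^{(l)}(\beta)|\lesssim n^{-d}\ \ (0\le l\le d-2)\}
 \lessapprox n^{p/2}+n^{p-d(d+1)/2}.
\end{equation}
For $p=16$ we also have
\begin{equation}\label{eq:mixed}
 \#\{\mathbf v:|P_{\mathbf v}(\beta)|,|P_{\mathbf v}'(\beta)|\lesssim n^{-3},\ |P_{\mathbf v}''(\beta)|\lesssim n^{-2}\}\lessapprox n^9.
\end{equation}
To see this, take $\delta_0=\cdots=\delta_3=n^{-3}$ and $\delta_4=n^{-2}$. Decoupling with $d=4$ into intervals of length $n^{-1/2}$ costs only $n^\varepsilon$. Decoupling each of them with $d=3$ into intervals of length $1/n$ costs $n^{1/16+\varepsilon}$. The count is thus $\lessapprox(n^{1/2+1/16})^{16}$.

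We return to \eqref{eq:sublevel}. Each set there is a union of $O(1)$ intervals, since $P=P_{\mathbf v}$ is a rational function of bounded degree. Let $J$ be one of them, of length $\lambda>0$. The denominator $\prod_i(x_i+\beta y_i)$ is $\asymp1$ and has bounded derivatives. Markov's inequality for the numerator therefore gives
\begin{equation}\label{eq:markov}
 |P^{(l)}|\lesssim_l\min(1,\lambda^{-l}T^{-1})\quad\text{on }J.
\end{equation}

\emph{Case (2).} There are $O(n^p)$ tuples, so the intervals with $\lambda\le n^{-p/2}$ contribute $O(n^{p/2})$. Let $d$ be the least positive integer with $d(d+1)\ge p$. Then $(d-2)p/2+d\le p^{3/2}$. On each remaining interval, \eqref{eq:markov} gives $|P^{(l)}|\lesssim n^{-d}$ for $l\le d-2$. Integrating \eqref{eq:count} over $\beta$ finishes this case.

\emph{Case (1).} Put $m=p/2-6\in\{1,2\}$. Since \eqref{eq:sublevel} decreases with $T$, we may take $T=n^{6+2m}$. We enlarge $J$ to the concentric interval $J'$ of length $D\lambda$, with $D$ as in the following table. Its last column bounds the number of tuples that satisfy the third column at a fixed $\beta$, by \eqref{eq:count} and \eqref{eq:mixed}.
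\[
\begin{array}{l|c|l|c}
 \text{range}&D&\text{bounds on }J'&\text{count}\\ \hline
 \lambda\le n^{-3-2m}&n^{3+m}&|P|\lesssim n^{-2}&n^{p-3}\\
 n^{-5}<\lambda\le n^{-2},\quad m=1&n&|P|,|P'|\lesssim n^{-3}&n^{8}\\
 n^{-7}<\lambda\le n^{-7/2},\quad m=2&n^2&|P|,|P'|\lesssim n^{-3}&n^{10}\\
 n^{-7/2}<\lambda\le n^{-3},\quad m=2&n&|P|,|P'|\lesssim n^{-3},\ |P''|\lesssim n^{-2}&n^9\\
 \lambda>n^{-1-m}&1&|P|,|P'|,|P''|\lesssim n^{-4}&n^{p/2}
\end{array}
\]
We check the third column. The last row is \eqref{eq:markov}. In the other rows $D\lambda\le1/n$, so $J'\subset[-2\beta_0,2\beta_0]$, and we use Taylor's formula about a point of $J$. In the first row, $|P|\lesssim D/T+(D\lambda)^2\lesssim n^{-2}$. In the next three rows,
\[
 |P'|\lesssim\frac1{\lambda T}+\frac D{T^{1/2}}+D^2\min(\lambda^2,T^{-2/3})+(D\lambda)^3\lesssim n^{-3},
\]
and the bound for $P$ follows by integration. In the fourth row, moreover, $|P''|\lesssim\lambda^{-2}T^{-1}+D\lambda\lesssim n^{-2}$.

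Since $|J|=|J'|/D$ and each tuple has $O(1)$ intervals, the contribution of a row to \eqref{eq:sublevel} is $\lessapprox$ its count divided by $D$. This quotient equals $n^{p/2}$ in every row.
\end{proof}

For small $T$ we use the amplitude dependent wave envelope estimate of Guth and Maldague. Let $f$ be a Schwartz function on $\R^3$ whose Fourier transform is supported within $1/T$ of a fixed linear image of the truncated light cone. For dyadic $\kappa\in[T^{-1/2},1]$, divide this neighborhood into sectors $\tau$ of angular width $\kappa$. Denote the narrowest sectors by $\nu$, and the corresponding Fourier projections by $f_\nu$.

Let $U_\tau$ be the box centered at $0$ with side $T\kappa^2$ along the generator of $\tau$, side $T$ along the normal, and third side $T\kappa$. Fix a function $\asymp(1+|\zeta|)^{-4}$ with compact Fourier support, and let $w_\tau$ be its $L^1$-normalized dilate adapted to $U_\tau$. Put $G_\tau=w_\tau*\sum_{\nu\subset\tau}|f_\nu|^2$. By \cite[Theorem~2]{GM}, for every $\alpha>0$,
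\begin{equation}\label{eq:GM}
 \alpha^4|\{|f|>\alpha\}|\le C_\varepsilon T^\varepsilon\sum_\kappa\sum_\tau
 \int_{\{C_\varepsilon T^\varepsilon G_\tau\ge\alpha^2\kappa^2\}}G_\tau^2.
\end{equation}
In \cite{GM} the right side is written in terms of the means of $\sum_{\nu\subset\tau}|f_\nu|^2$ over the tiles $U$ parallel to $U_\tau$. Such a mean is $O(G_\tau)$ at every point of $U$, which gives \eqref{eq:GM}.

\begin{lemma}\label{lem:two}
We have $\M_2(L,T)\lessapprox n(n^{-1/3}+T^{-1/4})$.
\end{lemma}

\begin{proof}
Suppose first that $T\le n^2$, and fix $\Lambda$ with $Z\lesssim L$. For any $|c_v|\le1$, consider
\[
 F(\xi,t)=\sideset{}{^*}\sum_{v/L\in\Delta_{2A}}c_v\e\bigl(\xi\cdot v+t\Phi(v/L)\bigr).
\]
We claim that the proportion of $(\xi,t)\in(\R^2/\Lambda^\vee)\times[0,T]$ with $|F|>\alpha$ is
\begin{equation}\label{eq:level}
 \lessapprox n^3\alpha^{-6}+Z^2n^3T^{-1}\alpha^{-4}.
\end{equation}

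After splitting the sum into $O(1)$ parts, we may assume that the points $(x,y,y^2/x)$ lie on a fixed linear image of the truncated light cone. Let $\psi$ be a Schwartz function with Fourier support in a small ball and $|\psi|\ge1$ on a large ball. Put
\[
 f=\sum_vf_v,\qquad f_v(\zeta)=c_v\psi(\zeta/T)\e\bigl(\zeta\cdot(x,y,y^2/x)\bigr).
\]
In the variables $\zeta=(L\xi,t)$, the torus has a fundamental domain of diameter $O(LZ)=O(T)$. So the proportion in question is $O(T^{-3}|\{|f|>\alpha\}|)$.

Each $f_v$ has $O(1)$ nonzero projections $f_{v,\nu}$. They satisfy $\|f_{v,\nu}\|_\infty\lesssim1$ and $\|f_{v,\nu}\|_2^2\lesssim T^3$. A sector $\tau$ involves $O(n\kappa)$ vectors, since $\kappa\ge1/n$. Write
\[
 G_\tau=\sum_{k\in\Lambda}G_{\tau,k},\qquad
 G_{\tau,k}=w_\tau*\sum_{\nu\subset\tau}\sum_vf_{v+k,\nu}\overline{f_{v,\nu}}.
\]
Then $\|G_{\tau,k}\|_\infty\lesssim n\kappa$ and $\|G_{\tau,k}\|_2^2\lesssim(n\kappa)^2T^3$. For fixed $\tau$, the Fourier supports of these functions have bounded overlap, because the points $k/L$ are separated by $\gtrsim1/T$.

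Put $r=L/(T\kappa^2)$. The Fourier support of $w_\tau$ shows that $G_{\tau,k}=0$ unless $k$ lies in an $O(r)\times O(r\kappa)$ rectangle about $0$ in the direction of $\tau$. A given $k\ne0$ lies in $O(r/|k|)$ of these rectangles. For every $r'>0$ there are $O((r'Z)^2)$ nonzero lattice vectors of length at most $r'$. Hence, for each $\kappa$,
\begin{equation}\label{eq:variance}
 \sum_\tau\|G_\tau-G_{\tau,0}\|_2^2\lesssim(n\kappa)^2T^3\sum_{0<|k|\lesssim r}\frac r{|k|}
 \lesssim(n\kappa)^2T^3r^2Z^2\le T^3\cdot\frac{Z^2n^3}T.
\end{equation}
If $\kappa$ exceeds a large multiple of $T^\varepsilon n/\alpha^2$, then $G_\tau\le2|G_\tau-G_{\tau,0}|$ on the domain of integration in \eqref{eq:GM}. For the other $\kappa$ we add the term
\[
 \sum_\tau\|G_{\tau,0}\|_2^2\lesssim T^3n^2\kappa\lessapprox T^3n^3\alpha^{-2}.
\]
Together with \eqref{eq:GM} and \eqref{eq:variance}, this proves \eqref{eq:level}.

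For general $T$, cover $[T,2T]$ by intervals of length $T'=\min(T,n^2)$. On each of them apply \eqref{eq:level} with $T'$, absorbing the initial phase in $c_v$. By \eqref{eq:bernstein}, the proportion of $t\in[T,2T]$ with $\|F_\Lambda(\cdot\,;\Delta_{2A},t\Phi)\|_\infty>\alpha$ is
\[
 \lessapprox n^4\alpha^{-6}+Z^2n^4T'^{-1}\alpha^{-4}.
\]
The mean square of this norm is therefore $\lessapprox n^{4/3}+Zn^2T'^{-1/2}$. The same bound is trivial when $Z/L$ is large. By Siegel's mean value formula, the set $\{Z>Z_0\}$ has measure $O(Z_0^{-2})$ in $X$, so $Z$ is integrable. The lemma now follows from \eqref{eq:free}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

When $L$ is replaced by $L/j$, the hypotheses of Lemmas~\ref{lem:twelve}, \ref{lem:high} and \ref{lem:two} persist, and each bound decreases by a factor of at least $j$. So for admissible $L$ and $n=L^2$, Lemma~\ref{lem:transfer} gives
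\begin{equation}\label{eq:master}
 \frac{|S(H)|}{H^2}\lessapprox\Bigl(1+\frac{T^2}{Q^2}\Bigr)^{1/p}\times
 \begin{cases}
 n^{-1/3}+T^{-1/4},&p=2,\\
 n^{-5/12}+T^{-5/24},&p=12,\\
 n^{-1/2+1/p},&p\text{ and }T\text{ as in Lemma~\ref{lem:high}}.
 \end{cases}
\end{equation}
By \eqref{eq:parameters}, $T=RL^4/H^3$ and $T^2/Q^2=R^2L^{10}/H^8$. The high frequencies need only the smoothness $5/2$.

\begin{proposition}\label{prop:common}
Let $s\ge5/2$ and $23/37\le\theta\le5/8$. Then \eqref{eq:goal} holds for $4-6\theta\le h\le1-\theta$.
\end{proposition}

\begin{proof}
Choose $L$ so that $T=Q=(RH)^{1/5}$. Then $n=R^{(8h-2)/5}$. This choice is admissible, because $1/4\le h\le14/37<3/7$. The first two cases of \eqref{eq:master} give the savings
\[
 \mu_2=\min\Bigl(\frac{8h-2}{15},\frac{1+h}{20}\Bigr),\qquad
 \mu_{12}=\min\Bigl(\frac{8h-2}{12},\frac{1+h}{24}\Bigr).
\]
The saving $\mu_{12}$ satisfies \eqref{eq:goal} for $4-6\theta\le h\le24\theta/11-1$. The saving $\mu_2$ does so for $19-30\theta\le h\le20\theta/9-1$. For $\theta\ge23/37$ we have
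\[
 19-30\theta\le\frac{13}{37}\le\frac{24\theta}{11}-1,\qquad
 1-\theta\le\frac{14}{37}\le\frac{20\theta}9-1,
\]
so the two intervals cover the stated range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $s=11/4$ and $\theta=23/37$. By Proposition~\ref{prop:common}, it remains to obtain the saving $h/2-9/74$ for $9/37\le h\le10/37$.

For $p\in\{14,16\}$, define $L$ by $L^{2p-16}=R/H^3$. Then $T=n^{p-6}$. If $L$ is admissible, \eqref{eq:master} gives a saving $\mu_p$ with
\[
 R^{p\mu_p}=\min\bigl(L^{p-2},\,L^{p-12}H^8R^{-2}\bigr).
\]

For $9/37\le h\le29/111$, take $p=16$. Then $T=R^{5(1-3h)/4}$ and $Q=R^{(19h-1)/16}$. The lower bound in \eqref{eq:admissible} is clear. The upper bound $T\le Q^{3/2}$ amounts to $h\ge43/177$, which holds. In this range
\[
 16\mu_{16}=\min\Bigl(\frac{7(1-3h)}8,\frac{29h-7}4\Bigr)\ge8h-\frac{72}{37}.
\]

For $29/111\le h\le10/37$, take $p=14$. Then $T=R^{4(1-3h)/3}$ and $Q=R^{(15h-1)/12}$. Again the lower bound in \eqref{eq:admissible} is clear, and the upper bound amounts to $h\ge35/141$, which holds. In this range
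\[
 14\mu_{14}=\min\Bigl(1-3h,\frac{45h-11}6\Bigr)\ge7h-\frac{63}{37}.
\]
In both cases $\mu_p\ge h/2-9/74$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:threshold}}\label{sec:threshold}

Put
\[
 \theta=\frac s{2s-1},\qquad h_0=2\theta-1=\frac1{2s-1},\qquad \eta=s-\frac52.
\]
Jarn\'ik \cite{Jarnik} built convex curves through many lattice points by using all short primitive directions. We use the same directions, but arrange for the supporting lines to be lattice lines.

\begin{lemma}\label{lem:lower}
There is a $C^s$ oval $\Omega$ such that, for every integer $j\ge2$, we have $\E_\Omega(R,0)<-R^{\theta-1/j}$ for some $R>j$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be a small open ball about the constant $1$ in $C^s(S^1)$. Its elements are support functions of $C^s$ ovals with $\rho\asymp1$. Let $\mathcal U_j\subset\mathcal B$ be the set on which the conclusion holds for a given $j$. It is open, because lattice points outside the closed set $R\Omega$ stay outside under small perturbations. By Baire's theorem, it suffices to show that $\mathcal U_j$ is dense.

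Take $\phi\in\mathcal B$, let $R$ be large, and put $H=R^{(1-1/j)h_0}$. The angle between distinct primitive vectors $v,v'$ is at least $(|v||v'|)^{-1}$. Hence the arcs of radius $(4|v|H)^{-1}$ about the points $v/|v|$ are disjoint, as $v$ runs over the primitive vectors with $|v|\le H$. On each arc, add to $\phi$ a smooth bump of height at most $(R|v|)^{-1}$, so that $R\phi(v)$ becomes an integer. The total perturbation has $C^s$ norm
\[
 \lesssim\max_{1\le|v|\le H}\frac{(|v|H)^s}{R|v|}\le\frac{H^{2s-1}}R=R^{-1/j}.
\]
By homogeneity, now $R\phi(v)\in\Z$ for every $v\in\Z^2$ with $|v|\le H$.

Apply Lemma~\ref{lem:poisson} to the new oval with $z=0$ and $\delta=1/H$. Choose $\chi\ge0$ of integral one, with $\widehat\chi\ge0$ supported in the unit disc. Every cosine that occurs in \eqref{eq:poisson} equals $-1/\sqrt2$, so $\E^*(R,0)\le-c_0\sqrt{RH}$ for a constant $c_0>0$. By periodicity, $\E_\Omega(R,z)\le-c_0\sqrt{RH}$ for some $z\in[0,1]^2$. Translating $\Omega$ by $z/R$ changes $\phi$ by $O(1/R)$ in $C^s$. Since $c_0\sqrt{RH}>R^{\theta-1/j}$ for large $R$, the resulting support function lies in $\mathcal U_j$.
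\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Lemma~\ref{lem:lower} gives the lower bound in \eqref{eq:threshold}. For the upper bound we may assume $s\le23/9$, since $\theta(s)\le2/3$ always and $C$ may be enlarged. Then $23/37\le\theta\le5/8$, and Proposition~\ref{prop:common} covers $h\ge4-6\theta$.

In the remaining range write $h=h_0+y$, where
\[
 0\le y\le5-8\theta=\frac{2\eta}{2s-1}\le\frac\eta2.
\]
The saving required in \eqref{eq:goal} is $y/2$. If $y\le162^2\eta^3$, we use the trivial bound. This raises the final exponent by at most $162^2\eta^3/2$.

Suppose that $y>162^2\eta^3$, and take $L=R^{3y/4}$. Then
\[
 T=R^{1-3h_0}\ge R^{1/4},\qquad RHQ^{-2s}=R^{(1-s/2)y}\le1,\qquad n=R^{3y/2}\le R^\eta,
\]
so $L$ is admissible. Moreover,
\[
 T^2/Q^2=R^{2-8h_0-y/2}\le R^\eta.
\]
Let $p$ be the least even integer with $p\ge8\eta/y$. Then $16\le p\le9\eta/y$, so $p$ is bounded in terms of $s$. Also
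\[
 \frac{3y}2\,p^{3/2}\le\frac{81}2\,\eta^{3/2}y^{-1/2}\le\frac14.
\]
Hence $T\ge n^{p^{3/2}}$, and the last case of \eqref{eq:master} applies:
\[
 \frac{|S(H)|}{H^2}\lessapprox n^{-1/2}(nR^\eta)^{1/p}\le R^{-3y/4+2\eta/p}\le R^{-y/2}.
\]
This proves \eqref{eq:threshold}.

In particular $\theta(5/2)=5/8$ and $\theta(5/2+\eta)=5/8-\eta/16+O(\eta^2)$. As $\theta(s)$ is nonincreasing, it is less than $5/8$ exactly when $s>5/2$.
\end{proof}

\end{document}
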